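\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Dn}{\mathcal{D}_n}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\bl}{{\bullet}}
\newcommand{\wh}{{\circ}}

\title{Fully Packed Loop configurations in two colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Fully Packed Loop configuration (FPL) on the $n\times n$ grid, taken together with its complement, has a black link pattern, a white link pattern and a number of closed loops. The Razumov--Stroganov correspondence describes the distribution of the first of these three statistics.

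We determine their joint distribution. For every loop weight $\tau$, the matrix counting FPLs by their two link patterns intertwines the Temperley--Lieb transfer matrices of the two colours. Moreover, its product with the meander matrix is an explicit $n\times n$ determinant in the first $n$ coefficients of the transfer matrix. Setting $\tau=1$ and forgetting one colour gives a proof of the Razumov--Stroganov correspondence by the Yang--Baxter equation.
\end{abstract}

\maketitle

\section*{Introduction}

Colour the edges of an $n\times n$ grid black and white, with two edges of each colour at every vertex and with alternating colours along the boundary. The result is a Fully Packed Loop configuration, or FPL. These objects encode alternating sign matrices, which were counted by Zeilberger~\cite{Zeil} and Kuperberg~\cite{Kup}.

The black paths of an FPL pair up the black boundary edges into a link pattern. Let $A_\pi$ be the number of FPLs for which this pattern is $\pi$. Razumov and Stroganov~\cite{RS} conjectured that $(A_\pi)$ is the ground state of the Temperley--Lieb Hamiltonian with loop weight $1$. Cantini and Sportiello proved this~\cite{CS1} and later refined it~\cite{CS2}. The search for explicit expressions for the $A_\pi$, and for further linear relations among them, is the subject of Nadeau's article~\cite{Nad}, which was the starting point of this work.

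The articles~\cite{CS1,CS2,Nad} all rely on Wieland's gyration~\cite{Wie}, and gyration controls more than the black pattern. It rotates the black pattern one way, rotates the white pattern the other way, and preserves the total number of closed loops. This suggests asking for a Razumov--Stroganov correspondence for the whole triple. The lack of one was pointed out by Sportiello in lectures on joint work with Cantini~\cite{Sp1,Sp2}.

Let $\bA$ be the matrix which counts FPLs by their black and white patterns, with a weight $\tau$ for each closed loop. Our results are the following.

\begin{itemize}
\item A two-colour correspondence for every $\tau$ (Theorem~\ref{th:commute}): applying the Hamiltonian, or the transfer matrix, to the black pattern has the same effect on $\bA$ as applying it to the white pattern. Wieland's symmetry and the Razumov--Stroganov correspondence are special cases.
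\item A determinant formula for $\bA$ (Theorem~\ref{th:det}), which gives the number of FPLs with any prescribed triple. It follows from an identity with $2n$ spectral parameters (Theorem~\ref{th:inhom}).
\item As consequences, an expression for the numbers $A_\pi$ (Corollary~\ref{cor:one}), and a relation between FPLs and the Temperley--Lieb ground state for every $\tau>0$ (Corollary~\ref{cor:ground}).
\end{itemize}

The closest earlier work is~\cite{Sp2}, which announces progress towards a two-colour conjecture in terms of cylindrical link patterns and loop models on finite cylinders. This may well be related to Theorem~\ref{th:det}. We know its content only from the abstract, and make no claim about its precise statement. Symmetry classes, which are the subject of the conjectures in~\cite{Sp1}, are not treated here.

Several ingredients of the proof are known. The two-colour model with equal loop weights is integrable in the bulk~\cite{DN,JZ}. The local move of Section~\ref{sect:osc} is Wieland's. Applying such moves in other orders is in the spirit of~\cite{SW}, and the move is akin to the square move on webs~\cite{GPPSS}. Domain wall partition functions with values in a Hecke algebra appear in~\cite{GZ}, and the insertion of an arch under an inhomogeneous transfer matrix is used in~\cite{DZ}. The final interpolation follows Korepin and Izergin~\cite{Kor,Ize}, and the shape of our determinant is modelled on Kostov's form of Izergin's~\cite{Kos,FW}.

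Section~\ref{sect:fpl} contains the definitions and the main statements. In Section~\ref{sect:osc} we replace FPLs by osculating paths without changing the triple. Section~\ref{sect:rec} introduces spectral parameters and derives a recurrence. Section~\ref{sect:T} collects properties of the transfer matrix, and Section~\ref{sect:proof} completes the proofs.

\section{Fully Packed Loop configurations and pairs of link patterns}
\label{sect:fpl}

\subsection{Black and white link patterns}
Let $G_n$ be the grid with $n\times n$ vertices and $4n$ external edges. We number the external edges $1,\dots,4n$ clockwise, starting with the lowest one on the left side. Let $\Dn$ be the set of \emph{link patterns}, that is, noncrossing perfect matchings of $2n$ points on a circle. The points are labelled $1,\dots,2n$, and labels are read modulo $2n$.

\begin{defi}
An \emph{FPL} of size $n$ is a black and white colouring of the edges of $G_n$ in which every vertex meets two edges of each colour, the odd external edges are black, and the even ones are white.
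\end{defi}

Give the external edge $2k-1$ the black label $k$, and the external edge $2k$ the white label $n+1-k$. The two labellings thus run in opposite directions. The black and the white paths of an FPL $F$ define link patterns $\pi_\bl(F)$ and $\pi_\wh(F)$. Let $\ell(F)$ be the number of closed loops of both colours together.

\begin{defi}[The matrix $\bA$]
For $\pi,\sigma\in\Dn$, let $\bA_{\pi\sigma}$ be the sum of $\tau^{\ell(F)}$ over the FPLs $F$ with $\pi_\bl(F)=\pi$ and $\pi_\wh(F)=\sigma$.
\end{defi}

\subsection{The Temperley--Lieb loop model}
Write $\tau=q+q^{-1}$. Let $L_n$ be the vector space with basis $\Dn$ over $\mathbb{Q}(q)$, to which we adjoin further variables when needed. Matrices indexed by $\Dn$ act on $L_n$, and $\tp$ denotes transposition. Whenever diagrams are glued, each closed loop is erased and replaced by a factor $\tau$.

The operator $e_i$ joins the strands ending at $i$ and $i+1$, and creates a new arch $\{i,i+1\}$. The \emph{Hamiltonian} is $H=e_1+\dots+e_{2n}$.

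The \emph{meander matrix} $\bM$ has entries $\bM_{\pi\sigma}=\tau^k$, where $k$ is the number of loops formed by gluing $\pi$ to $\sigma$ along equal labels. We have $1\le k\le n$, with $k=n$ exactly when $\pi=\sigma$. Hence $\det\bM$ is a monic polynomial in $\tau$, and $\bM$ is invertible over $\mathbb{Q}(q)$.

Now draw a link pattern in a disc and surround it by a ring of $2n$ square tiles. Tile $k$ has an \emph{inner} side at the point $k$, an \emph{outer} side, a \emph{previous} side shared with tile $k-1$, and a \emph{next} side shared with tile $k+1$. A tile is filled in one of two ways:
\begin{itemize}
\item a \emph{forward} tile joins outer to next, and inner to previous;
\item a \emph{backward} tile joins outer to previous, and inner to next.
\end{itemize}
Each filling of the ring produces a link pattern on the outer sides. Summing over all fillings, with a weight $u$ per backward tile, defines the \emph{transfer matrix}
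\[
\bt(u)=\sum_{m=0}^{2n}\bt_mu^m .
\]
Here $\bt_0$ is a rotation by one step and $\bt_1=\bt_0H$. We put $\bt_m=0$ for $m<0$. The $\bt_m$ commute with each other, see Lemma~\ref{lem:standard}.

A ring placed between two link patterns can be read from either side, and exchanging inner and outer sides exchanges the two kinds of tiles. The same remark applies to $e_i$, so
\begin{equation}
\label{eq:adjoint}
\bM\bt_m=\bt_{2n-m}^{\tp}\bM,\qquad \bM e_i=e_i^{\tp}\bM .
\end{equation}

\subsection{The two-colour correspondence}

\begin{thm}
\label{th:commute}
For all $n\ge1$ and all $\tau$, we have
\[
H\bA=\bA H^{\tp},\qquad\text{and}\qquad \bt_m\bA=\bA\,\bt_{2n-m}^{\tp}\quad(0\le m\le 2n).
\]
\end{thm}

The first identity can be written
\[
\sum_F\tau^{\ell(F)}\,H\pi_\bl(F)\otimes\pi_\wh(F)=\sum_F\tau^{\ell(F)}\,\pi_\bl(F)\otimes H\pi_\wh(F).
\]
In the second, the index $2n-m$ only reflects the opposite directions of the two labellings. The case $m=0$ is Wieland's rotational symmetry.

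The next result identifies $\bA$ among the solutions of these equations.

\begin{thm}
\label{th:det}
For all $n\geq1$,
\begin{equation}
\label{eq:det}
\bA\bM=\det_{0\le i,k\le n-1}\left(q^{-1}\,\bt_{i-k}+(-1)^k\,q\binom{k}{n-1-i}\tau^{\,i+k+1-n}\right).
\end{equation}
\end{thm}

The determinant is taken in the commutative algebra generated by the $\bt_m$, scalars standing for multiples of the identity. The binomial coefficient vanishes when the exponent of $\tau$ is negative, so both sides are matrices over $\mathbb{Z}[q,q^{-1}]$. Multiplying by $\bM^{-1}$ and extracting the coefficient of $\tau^\ell$ gives the number of FPLs with two given patterns and $\ell$ loops.

Both theorems are proved in Section~\ref{sect:proof}.

\begin{ex}
For $n=2$ the matrix $\bA$ is the identity, $\bt_0^2=1$ and $\bt_1=2+2\tau\bt_0$. The right side of~\eqref{eq:det} is
\[
\det\begin{pmatrix}q^{-1}\bt_0&-q\\ q^{-1}\bt_1+q&q^{-1}\bt_0-q\tau\end{pmatrix}=\tau^2+\tau\bt_0=\bM .
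\]

Closed loops first occur for $n=4$. Describe a pattern by the set of $i$ such that $\{i,i+1\}$ is an arch. The $14$ patterns are $\mu_k=\{k,k+4\}$, $\nu_k=\{k,k+3,k+5\}$ and $\omega_k=\{k,k+2,k+4,k+6\}$. With $\bar\nu_k=\nu_k+\nu_{k+2}+\nu_{k+4}+\nu_{k+6}$, one finds
\begin{align*}
\bA\mu_k&=\mu_k, & H\mu_k&=2(\tau\mu_k+\nu_k+\nu_{k+4}+\omega_k),\\
\bA\nu_k&=\nu_k+\nu_{k+4}+\omega_k, & H\nu_k&=3\tau\nu_k+\mu_k+\nu_{k+3}+\nu_{k+5}+2\omega_{k+1},\\
\bA\omega_k&=\bar\nu_k+2\omega_k+\tau\omega_{k+1}, & H\omega_k&=4\tau\omega_k+\bar\nu_{k+1}.
\end{align*}
Both $\bA$ and $H\bA$ are symmetric, in agreement with Theorem~\ref{th:commute}.
\end{ex}

\subsection{Consequences}

\begin{cor}
\label{cor:one}
Let $q=e^{\mathrm{i}\pi/3}$, so that $\tau=1$. The determinant in~\eqref{eq:det} sends every link pattern to the vector $\Psi=\sum_\pi A_\pi\,\pi$. Moreover $H\Psi=2n\Psi$.
\end{cor}

\begin{proof}
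All entries of $\bM$ equal $1$, so every column of $\bA\bM$ is $\Psi=\bA\mathbf{1}$, where $\mathbf{1}$ is the sum of all patterns. Since $H^{\tp}\mathbf{1}=2n\mathbf{1}$, Theorem~\ref{th:commute} gives $H\Psi=2n\Psi$.
\end{proof}

The last assertion is the theorem of~\cite{CS1}, which is not used in this article. It has an analogue for every $\tau>0$. The matrix $H$ is then nonnegative and irreducible. Let $\psi$ be its Perron--Frobenius eigenvector, normalized so that its entries sum to $1$. As $\bt_m$ commutes with $H=\bt_0^{-1}\bt_1$, we have $\bt_m\psi=t_m\psi$ for some numbers $t_m$. Let $\Lambda$ be the scalar determinant obtained from~\eqref{eq:det} by replacing each $\bt_m$ with $t_m$.

\begin{cor}
\label{cor:ground}
For $\tau>0$, gluing $\psi$ to the white ends of all FPLs reproduces $\psi$ on the black ends:
\[
\sum_F\tau^{\ell(F)}\,(\bM\psi)_{\pi_\wh(F)}\;\pi_\bl(F)=\Lambda\,\psi .
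\]
In particular $\sum_F\tau^{\ell(F)}$ lies between $\tau^{-1}\Lambda$ and $\tau^{-n}\Lambda$.
\end{cor}

\begin{proof}
Apply~\eqref{eq:det} to $\psi$. For the bounds, sum the coordinates and note that each entry of $\bM\psi$ lies between $\tau$ and $\tau^n$.
\end{proof}

\section{From loops to osculating paths}
\label{sect:osc}

We embed FPLs in a family of models indexed by height functions, and show that all of them have the same matrix $\bA$.

\subsection{Height functions}
The \emph{cells} of $G_n$ are its square faces together with the $4n$ boundary regions between consecutive external edges. We index them by $(i,j)\in\{0,\dots,n\}^2$, with $(0,0)$ at the bottom left. Two cells are adjacent if an edge separates them. Let $c_p$ be the boundary cell between the external edges $p$ and $p+1$, with $p$ taken modulo $4n$. Thus $c_0=(0,0)$.

A \emph{height function} is an integer function $g$ on the cells such that $g(i,j)\equiv i+j\pmod 2$ and values on adjacent cells differ by $1$. On the four cells around a vertex, $g$ takes two or three values, and we call the vertex \emph{flat} or \emph{sloped} accordingly. At a sloped vertex the lowest and highest cells are diagonally opposite. The two edges of the vertex which border the lowest cell form its \emph{lower pair}, and the other two form its \emph{upper pair}.

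\begin{defi}
A \emph{$g$-configuration} is a black and white colouring of the edges of $G_n$ such that:
\begin{enumerate}
\item a flat vertex meets two edges of each colour;
\item at a sloped vertex, the lower and upper pairs contain equally many black edges;
\item the external edge $p$ is black if and only if $g(c_p)>g(c_{p-1})$.
\end{enumerate}
\end{defi}

At a vertex where both colours occur, we join the edges of equal colour. A monochromatic vertex is sloped. There we join the two edges of the lower pair to each other, and likewise those of the upper pair. The external edge $p$ receives the label
\begin{equation}
\label{eq:labels}
\frac{p+g(c_p)}2\ \text{ if it is black},\qquad n+1-\frac{p-g(c_p)}2\ \text{ if it is white},
\end{equation}
modulo $2n$. Going clockwise, black labels increase by one and white labels decrease by one. Every $g$-configuration therefore has a triple $(\pi_\bl,\pi_\wh,\ell)$.

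Let $g_0$ be the height function with values in $\{0,1\}$. All its vertices are flat, and $g_0$-configurations are exactly FPLs, labelled as in Section~\ref{sect:fpl}.

\subsection{Lowering a cell}
For a cell $c$, let $W_c$ be Wieland's local involution. It does nothing if $c$ is an inner cell whose four edges alternate in colour. Otherwise it changes the colour of every edge bordering $c$.

\begin{lemma}
\label{lem:flip}
Let $c$ be a local maximum of $g$, and let $g'$ be obtained by subtracting $2$ from $g(c)$. Then $W_c$ is a bijection from $g$-configurations to $g'$-configurations which preserves $(\pi_\bl,\pi_\wh,\ell)$.
\end{lemma}

\begin{proof}
The cells adjacent to $c$ all have the same height $h$. Let $v$ be a vertex of $c$. Call the two edges at $v$ which border $c$ \emph{near}, and the other two \emph{far}. The cell opposite to $c$ at $v$ has height $h\pm1$. So $v$ is flat for one of $g,g'$ and sloped for the other, and in the sloped case its two pairs are the near edges and the far edges.

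Let $k$ and $k'$ be the numbers of black near and far edges at $v$. The condition at $v$ is $k'=2-k$ in the flat case and $k'=k$ in the sloped case. The map $W_c$ fixes $k'$ and always replaces $k$ by $2-k$. If $c=c_p$ is a boundary cell, $W_c$ also changes the colours of the external edges $p$ and $p+1$, as condition (3) requires. Hence $W_c$ is a bijection between the two sets. In the boundary case, \eqref{eq:labels} gives the black one of these two edges the label $(p+h+1)/2$ and the white one the label $n+1-(p-h+1)/2$, both for $g$ and for $g'$.

Call $v$ \emph{mixed} if $k=1$. This property is unchanged by $W_c$. At a mixed vertex, each near edge is joined to the far edge of its colour. At any other vertex of $c$, flat or sloped, the near edges are joined to each other, and so are the far edges. There are four cases.
\begin{itemize}
\item $c$ is an inner cell with no mixed vertex. Its border is a closed loop, which changes colour.
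\item $c$ is an inner cell with two mixed vertices. Before and after the move, its border consists of a black path and a white path between these vertices.
\item $c$ is an inner cell with four mixed vertices. Nothing changes.
\item $c$ is a boundary cell. Its two external edges have different colours and it has at most two vertices, so exactly one vertex is mixed. Before and after the move, the border of $c$ joins this vertex to the same black label and the same white label.
\end{itemize}
In each case the triple is preserved.
\end{proof}

\subsection{Osculating configurations}
An \emph{osculating configuration} is a $g_1$-configuration for $g_1(i,j)=i+j$. Starting from $g_1$, lower a cell of maximal height as long as this height is at least $2$. Heights stay nonnegative, so the process ends at $g_0$. Lemma~\ref{lem:flip} gives the following.

\begin{prop}
\label{prop:bij}
There is a bijection between osculating configurations and FPLs of size $n$ which preserves $(\pi_\bl,\pi_\wh,\ell)$.
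\end{prop}

Let us describe osculating configurations directly. Number the rows $1,\dots,n$ from bottom to top, and the columns $n+1,\dots,2n$ from left to right. The external edges are black on the left and top sides, and white on the right and bottom sides. By~\eqref{eq:labels}, both ends of the row or column $k$ have label $k$.

At every vertex the lower pair consists of the left and bottom edges. A vertex is therefore of one of four types:
\begin{itemize}
\item \emph{monochromatic};
\item a \emph{crossing}: the horizontal edges have one colour and the vertical edges have the other;
\item a \emph{positive turn}: the left and top edges are black, the others white;
\item a \emph{negative turn}: the left and top edges are white, the others black.
\end{itemize}
A row starts black, ends white, and changes colour exactly at the turns. It thus has one more positive turn than negative turns.

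\section{Recurrences for the weighted enumeration}
\label{sect:rec}

\subsection{Spectral parameters}
Put $\delta=q-q^{-1}$ and
\[
a(x,y)=\frac{qy-q^{-1}x}{\delta},\qquad b(x,y)=\frac{x-y}{\delta}.
\]
Writing $a,b$ for $a(x,y),b(x,y)$, we have
\begin{gather}
\label{eq:ab1}
a+qb=x,\qquad a+q^{-1}b=y,\qquad a+\tau b=a(y,x),\\
\label{eq:ab2}
a(qx,q^{-1}y)=b(y,x),\qquad b(qx,q^{-1}y)=a(y,x).
\end{gather}

Let $z=(z_1,\dots,z_{2n})$ be variables. Attach $x_i=qz_i$ to the row $i$ and $y_j=q^{-1}z_j$ to the column $j$. We enlarge the set of osculating configurations by allowing both noncrossing connections at each monochromatic vertex. The vertex in row $i$ and column $j$ gets the following weight.
\[
\begin{array}{l|c}
\text{positive turn}&1\\
\text{negative turn}&x_iy_j\\
\text{crossing}&b(x_i,y_j)\\
\text{monochromatic, joining left--bottom and top--right}&b(x_i,y_j)\\
\text{monochromatic, joining left--top and bottom--right}&a(x_i,y_j)
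\end{array}
\]
Closed loops have weight $\tau$. Let $\bA(z)_{\pi\sigma}$ be the total weight of the configurations with black pattern $\pi$ and white pattern $\sigma$, and set
\[
\bZ_n(z)=\bA(z)\bM .
\]
To apply $\bZ_n(z)$ to a link pattern, one glues this pattern to the white ends and reads off the black pattern.

When all $z_k$ equal $1$, the last weight in the table is $0$ and the others are $1$. So Proposition~\ref{prop:bij} gives
\begin{equation}
\label{eq:hom}
\bZ_n(1,\dots,1)=\bA\bM .
\end{equation}
Row $n$ contains a positive turn, and therefore
\begin{equation}
\label{eq:deg}
\deg_{z_n}\bZ_n(z)\le n-1 .
\end{equation}

\subsection{The exchange relation}
Regard a vertex as an operator on two strands, with inputs (left, bottom) and outputs (top, right). Let $U$ act on two strands of the same colour as the Temperley--Lieb generator $e$, which joins the two inputs and joins the two outputs. On strands of different colours, let
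\[
U(\bl\wh)=q\,(\bl\wh)+(\wh\bl),\qquad U(\wh\bl)=(\bl\wh)+q^{-1}(\wh\bl),
\]
each input being joined to the output of its colour. Set $\check R(x,y)=a(x,y)+b(x,y)U$.

By~\eqref{eq:ab1}, $\check R(x_i,y_j)$ reproduces the table, except that positive and negative turns have weights $x_i$ and $y_j$. By the count of turns in each row, this change only multiplies $\bA(z)$ by $x_1\cdots x_n$.

\begin{lemma}[Yang--Baxter equation]
\label{lem:ybe}
On three strands, with $\check R_i$ acting on the strands $i$ and $i+1$,
\[
\check R_1(y,y')\check R_2(x,y')\check R_1(x,y)=\check R_2(x,y)\check R_1(x,y')\check R_2(y,y').
\]
That is, the two sides give the same weight to each colouring and pairing of the six ends.
\end{lemma}

\begin{proof}
Let $S=U-q^{-1}$. From $U^2=\tau U$ we get $S^2=\delta S+1$ and $\check R(x,y)=(xS-yS^{-1})/\delta$. By the usual Baxterization of Hecke generators~\cite{Jon}, the lemma follows from this quadratic relation and the braid relation $S_1S_2S_1=S_2S_1S_2$. For three strands of one colour, the braid relation holds in the Temperley--Lieb algebra.

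For two black strands and one white strand, let $v_1=\wh\bl\bl$, $v_2=\bl\wh\bl$ and $v_3=\bl\bl\wh$. Let $\gamma=e-q^{-1}$ act on the two black strands. The images of $(v_1,v_2,v_3)$ are
\[
(v_2,\ v_1+\delta v_2,\ \gamma v_3)\ \text{ under }S_1,\qquad (\gamma v_1,\ v_3,\ v_2+\delta v_3)\ \text{ under }S_2 .
\]
Since $\gamma^2=\delta\gamma+1$, both sides of the braid relation send $(v_1,v_2,v_3)$ to
\[
(\gamma v_3,\ \gamma v_2+\delta\gamma v_3,\ \gamma v_1+\delta\gamma v_2+\delta\gamma^2v_3).
\]
For two white strands, take $v_1=\wh\wh\bl$, $v_2=\wh\bl\wh$, $v_3=\bl\wh\wh$ and exchange the roles of $S_1$ and $S_2$.
\end{proof}

On $L_n$ define $R_j(x,y)=a(x,y)+b(x,y)e_j$. By~\eqref{eq:ab1},
\begin{equation}
\label{eq:unit}
R_j(x,y)R_j(y,x)=a(x,y)a(y,x).
\end{equation}
Let $s_jz$ be $z$ with $z_j$ and $z_{j+1}$ exchanged.

\begin{prop}
\label{prop:exch}
For $n<j<2n$ we have $R_j(z_j,z_{j+1})\,\bZ_n(z)=\bZ_n(s_jz)\,R_j(z_j,z_{j+1})$.
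\end{prop}

\begin{proof}
Place a vertex $\check R(y_j,y_{j+1})$ with black outputs above the columns $j$ and $j+1$. It is then entirely black, and acts on the black pattern as $R_j(y_j,y_{j+1})=q^{-1}R_j(z_j,z_{j+1})$. Move it down through the $n$ rows by Lemma~\ref{lem:ybe}. This exchanges $y_j$ and $y_{j+1}$ in the grid. Below the grid the extra vertex has white inputs, so it acts on the white pattern by the same operator. Thus
\[
R_j(z_j,z_{j+1})\bA(z)=\bA(s_jz)R_j(z_j,z_{j+1})^{\tp}.
\]
Multiply by $\bM$ and use~\eqref{eq:adjoint}.
\end{proof}

\subsection{Removing a row and a column}
\label{sub:XY}
Say that tile $k$ has \emph{parameter} $w$ if its forward filling has weight $a(z_k,w)$ and its backward filling has weight $b(z_k,w)$.

Fix $1\le m<2n$, write $\xi=z_m$, and suppose that $z_{2n}=q^2\xi$. Let $\hat z$ be $z$ without $z_m$ and $z_{2n}$, and index the points of $L_{n-1}$ by the remaining labels, in increasing order. We define two linear maps using open chains of tiles with parameter $\xi$. A chain with no tile is a single strand.
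\begin{itemize}
\item $X:L_{n-1}\to L_n$ attaches a chain of tiles to the points $m+1,\dots,2n-1$. The previous side of its first tile becomes the new point $m$, and the next side of its last tile becomes the new point $2n$.
\item $Y:L_n\to L_{n-1}$ attaches a chain of tiles to the points $1,\dots,m-1$. The previous side of its first tile is glued to the point $2n$, and the next side of its last tile is glued to the point $m$.
\end{itemize}

\begin{prop}
\label{prop:rec}
Let $n\geq2$ and $m=n$. At $z_{2n}=q^2z_n$ we have
\[
\bZ_n(z)=q^{n-1}X\,\bZ_{n-1}(\hat z)\,Y .
\]
\end{prop}

\begin{proof}
The top right vertex has a black top edge and a white right edge, so it is a crossing or a positive turn. As $x_n=y_{2n}$, a crossing has weight $0$. We may thus assume a positive turn, of weight $1$. A vertex whose top and right edges have the same colour is monochromatic. Starting from the corner, it follows that the rest of the top row is entirely black and the rest of the right column is entirely white. What remains is an arbitrary configuration of size $n-1$ with parameters $\hat z$.

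View the black vertex in column $j$ of the top row as a tile whose inner, outer, previous and next sides are its bottom, top, left and right edges. By~\eqref{eq:ab2}, its forward and backward weights are $b(x_n,y_j)=a(z_j,\xi)$ and $a(x_n,y_j)=b(z_j,\xi)$. The two ends of this chain are the black points $n$ and $2n$. Hence the top row acts as $X$.

Now glue a link pattern to the white ends. View the white vertex in row $i$ of the right column as a tile whose inner, outer, previous and next sides are its right, left, bottom and top edges. Its forward and backward weights are $a(x_i,y_{2n})=q\,a(z_i,\xi)$ and $b(x_i,y_{2n})=q\,b(z_i,\xi)$. The two ends of this chain are the white points $2n$ and $n$. Hence the glued pattern is transformed by $q^{n-1}Y$ before it meets the smaller grid.
\end{proof}

\section{Some properties of the transfer matrix}
\label{sect:T}

Let $T(w)=T(w|z)$ be the operator on $L_n$ given by the full ring of $2n$ tiles with parameter $w$, and let
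\[
P(w)=P(w|z)=\prod_{k=1}^{2n}a(z_k,w).
\]
Conjugating $T(w|z)$ by a rotation permutes the $z_k$ cyclically. The first lemma is classical, see~\cite{Bax,DZ}.

\begin{lemma}
\label{lem:standard}
We have $T(w)T(w')=T(w')T(w)$ and
\begin{equation}
\label{eq:RT}
R_j(z_j,z_{j+1})\,T(w|z)=T(w|s_jz)\,R_j(z_j,z_{j+1}).
\end{equation}
\end{lemma}

\begin{proof}
Tile $k$ is the one-colour vertex $\check R(z_k,w)$ with inputs (outer, previous) and outputs (next, inner). Lemma~\ref{lem:ybe} moves an extra vertex through the tiles $j$ and $j+1$, which gives~\eqref{eq:RT}. For two concentric rings, insert between the rings a vertex and its inverse, which exists by~\eqref{eq:unit}. Moving one of the two once around exchanges $w$ and $w'$.
\end{proof}

Let $\varphi_j:L_{n-1}\to L_n$ insert an arch $\{j,j+1\}$. Consider the tiles $j$ and $j+1$ placed on this arch, with forward and backward weights $(a,b)$ and $(a',b')$. The filling (forward, backward) has weight $ab'$. It creates an outer arch $\{j,j+1\}$ and lets the strand along the ring pass through. The other three fillings all give one and the same connection, with total weight $aa'+bb'+\tau ba'$. We conclude:
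\begin{equation}
\label{eq:arch}
\parbox{0.82\textwidth}{if $aa'+bb'+\tau ba'=0$, then $\varphi_j$ passes through the ring, deleting these two tiles and producing a factor $ab'$.}
\end{equation}

\begin{lemma}
\label{lem:fusion}
Let $n\geq 2$. In the setting of Section~\ref{sub:XY}, put $\kappa(w)=a(\xi,w)\,b(q^2\xi,w)$. Then
\begin{enumerate}
\item $T(w|z)\,X=\kappa(w)\,X\,T(w|\hat z)$;
\item $T(\xi|z)=q\xi^2\,XY$.
\end{enumerate}
Consequently $T(z_k)T(z_i)=0$ whenever $i\ne k$ and $z_k=q^2z_i$.
\end{lemma}

\begin{proof}
(1) We have $a(q^2\xi,z_j)=q\,b(z_j,\xi)$ and $b(q^2\xi,z_j)=q\,a(z_j,\xi)$. So tile $j$ of $X$, read from (previous, inner) to (outer, next), is $q^{-1}R_j(q^2\xi,z_j)$. Up to a power of $q$, the map $X$ is therefore
\[
R_{2n-1}(q^2\xi,z_{2n-1})\cdots R_{m+1}(q^2\xi,z_{m+1})\,\varphi_m .
\]
Moving $T$ through the factors $R_j$ by~\eqref{eq:RT} brings the parameter $q^2\xi$ to position $m+1$. A direct computation gives
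\[
a(x,w)a(x',w)+b(x,w)b(x',w)+\tau\, b(x,w)a(x',w)=w\,a(x',x).
\]
This vanishes for $(x,x')=(\xi,q^2\xi)$, so~\eqref{eq:arch} applies, with factor $\kappa(w)$.

(2) At $w=\xi$, tile $m$ is necessarily forward, with weight $\xi$, and tile $2n$ is necessarily backward, with weight $q\xi$. They join the chain of tiles $m+1,\dots,2n-1$ to the outer points $m$ and $2n$, and the chain of tiles $1,\dots,m-1$ to the inner points $2n$ and $m$. This is the diagram of $XY$.

Since $\kappa(q^2\xi)=0$, parts (1) and (2) give $T(z_{2n})T(z_m)=0$. The general case follows by rotation.
\end{proof}

\begin{lemma}
\label{lem:zero}
Let $\lambda_n=(-1)^nq^{n+1}$. For each $i$, both $T(z_i)$ and $P(z_i)$ are divisible by $z_i$, and $T(z_i)-\lambda_nP(z_i)$ is divisible by $z_i^2$.
\end{lemma}

\begin{proof}
By rotation we may take $i=1$. At $w=z_1$ the first tile has weights $(z_1,0)$, which proves the first assertion. Let $\Theta_n$ be the value of $T(z_1)/P(z_1)$ at $z_1=0$. It is the ring in which the first tile has weights $(1,0)$ and all others have weights $(1,-q)$. We must show that $\Theta_n=\lambda_n$.

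We have $\Theta_1=1-q\tau=-q^2=\lambda_1$. For $n\ge2$, every link pattern has an arch $\{j,j+1\}$ with $2\le j<2n$. Since $1+q^2-q\tau=0$, rule~\eqref{eq:arch} gives $\Theta_n\varphi_j=-q\,\varphi_j\Theta_{n-1}$ for these $j$. The claim follows by induction.
\end{proof}

\section{Proof of Theorems~\ref{th:commute} and~\ref{th:det}}
\label{sect:proof}

\subsection{The inhomogeneous formula}
For a polynomial $f(w)$, define the operator-valued polynomial
\[
\Phi[f](w)=f(w)\,T(w)-\lambda_n\,P(w)\,f(q^{-2}w).
\]
All its values commute, by Lemma~\ref{lem:standard}. Set
\begin{align*}
\bD_n(z)&=\det_{1\le i,k\le n}\bigl(\Phi[w^{k-1}](z_i)\bigr),\\
N_n(z)&=q^n\prod_{i=1}^nz_i^2\prod_{1\le i<k\le n}(z_k-z_i)\,a(z_i,z_k)\,a(z_k,z_i).
\end{align*}

\begin{thm}
\label{th:inhom}
For all $n\geq1$ we have $\bZ_n(z)=\bD_n(z)/N_n(z)$.
\end{thm}

\begin{proof}
For $n=1$ we have $\bZ_1=\tau$, $N_1=qz_1^2$, and
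\[
\bD_1=z_1a(z_1,z_2)+q^2z_1a(z_2,z_1)=q\tau z_1^2 .
\]
Let $n\ge2$, assume the result for $n-1$, and put $\bE_n=\bD_n/N_n$.

\smallskip
\emph{Step 1: $\bE_n$ is a polynomial in $z$.} Row $i$ of the determinant is divisible by $z_i^2$. For its first entry this is the second assertion of Lemma~\ref{lem:zero}, and for the other entries it follows from the first assertion. If $z_i=z_k$, two rows coincide.

Next suppose that $a(z_k,z_i)=0$ for some $i\ne k$ in $\{1,\dots,n\}$, that is, $z_k=q^2z_i$. Then $P(z_i)=0$, and the rows $i$ and $k$ are given by
\[
\Phi[f](z_i)=f(z_i)T(z_i),\qquad \Phi[f](z_k)=f(z_k)T(z_k)-\lambda_nP(z_k)f(z_i).
\]
Take the factor $T(z_i)$ out of row $i$. A row operation then removes the second term of row $k$, and $T(z_k)$ can be taken out as well. So $\bD_n$ is a multiple of $T(z_k)T(z_i)$, which is zero by Lemma~\ref{lem:fusion}.

The factors $z_i^2$, $z_k-z_i$ and $a(z_k,z_i)$ of $N_n$ are pairwise coprime in $\mathbb{Q}(q)[z]$. Hence $N_n$ divides every matrix entry of $\bD_n$.

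\smallskip
\emph{Step 2: degree.} In the variable $z_n$, row $n$ has degree at most $3n-1$ and every other row has degree at most $1$. The degree of $N_n$ is $3n-1$. Hence $\deg_{z_n}\bE_n\le n-1$.

\smallskip
\emph{Step 3: exchange relation.} The scalars $N_n$ and $P(z_1),\dots,P(z_n)$ are symmetric in $z_{n+1},\dots,z_{2n}$. By~\eqref{eq:RT}, $\bE_n$ therefore satisfies the relation of Proposition~\ref{prop:exch}.

\smallskip
\emph{Step 4: recurrence.} Let $z_n=\xi$ and $z_{2n}=q^2\xi$. Write $\hat\Phi$ for the analogue of $\Phi$ in size $n-1$, with parameters $\hat z$. For $f(w)=(w-\xi)h(w)$, the identity $a(q^2\xi,w)=q(w-\xi)/\delta$ gives
\[
P(w|z)\,f(q^{-2}w)=-q^{-1}(w-\xi)\,\kappa(w)\,P(w|\hat z)\,h(q^{-2}w).
\]
Together with Lemma~\ref{lem:fusion}(1) and $-q^{-1}\lambda_n=\lambda_{n-1}$, this yields
\begin{equation}
\label{eq:PhiX}
\Phi[f](w)\,X=(w-\xi)\,\kappa(w)\,X\,\hat\Phi[h](w).
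\end{equation}

By unitriangular column operations, we may compute $\bD_n$ with the polynomials $1$ and $(w-\xi)w^{k-1}$, $1\le k<n$, in place of $1,w,\dots,w^{n-1}$. Since $P(\xi)=0$, the last row becomes $(T(\xi),0,\dots,0)$. Expand along this row, then use Lemma~\ref{lem:fusion}(2) and~\eqref{eq:PhiX}:
\begin{align*}
\bD_n(z)&=(-1)^{n-1}\det_{1\le i,k<n}\bigl(\Phi[(w-\xi)w^{k-1}](z_i)\bigr)\;q\xi^2XY\\
&=q\xi^2\prod_{i<n}\bigl((\xi-z_i)\,\kappa(z_i)\bigr)\;X\,\bD_{n-1}(\hat z)\,Y .
\end{align*}
As $\kappa(z_i)=q\,a(\xi,z_i)\,a(z_i,\xi)$, the scalar in the last line is $q^{n-1}N_n(z)/N_{n-1}(\hat z)$. Thus
\[
\bE_n(z)=q^{n-1}X\,\bE_{n-1}(\hat z)\,Y\qquad\text{at }z_{2n}=q^2z_n .
\]

\smallskip
\emph{Step 5: interpolation.} Let $K=\bE_n-\bZ_n$. By Step 4, Proposition~\ref{prop:rec} and the induction hypothesis, $K$ vanishes at $z_{2n}=q^2z_n$.

Suppose that $K$ vanishes at $z_{j+1}=q^2z_n$, where $n<j<2n$. On the hyperplane $z_j=q^2z_n$ we then have $K(s_jz)=0$, so $R_j(z_j,z_{j+1})K(z)=0$ by Step 3 and Proposition~\ref{prop:exch}. The variables $z_j$ and $z_{j+1}$ remain independent there, so~\eqref{eq:unit} gives $K(z)=0$.

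As a polynomial in $z_n$, $K$ thus has the $n$ roots $q^{-2}z_{n+1},\dots,q^{-2}z_{2n}$. Its degree is at most $n-1$, by Step 2 and~\eqref{eq:deg}. Hence $K=0$.
\end{proof}

\subsection{The homogeneous limit}

\begin{proof}[Proof of Theorem~\ref{th:det}]
For polynomials $\phi_1,\dots,\phi_n$ over a commutative ring, the quotient $\det(\phi_k(w_i))/\prod_{i<k}(w_k-w_i)$ is a polynomial in the $w_i$ and in the coefficients of the $\phi_k$. At $w_1=\dots=w_n=1$ it is the determinant of the first $n$ Taylor coefficients of the $\phi_k$ at $1$. We apply this to Theorem~\ref{th:inhom} and set all $z_k$ equal to $1$, noting that $a(1,1)=1$.

Let $\mathcal{R}$ be the commutative $\mathbb{Q}(q)$-algebra generated by the $\bt_m$. The Taylor coefficients of $1,w,\dots,w^{n-1}$ form a unitriangular matrix. So, by~\eqref{eq:hom}, $q^n\bA\bM$ is the determinant of the endomorphism of the free $\mathcal{R}$-module $\mathcal{R}[w]/(w-1)^n$ which sends each polynomial $f$ of degree less than $n$ to $\Phi[f]$.

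We compute this determinant in another basis. Put $a=a(1,w)$, $b=b(1,w)$ and $u=b/a$. Then $u$ is a local coordinate at $w=1$, and
\[
a=\frac1{1+qu},\qquad T(w)=a^{2n}\,\bt(u),\qquad P(w)=a^{2n}.
\]
The polynomials $f_k=a^{n-1-k}b^k=a^{n-1}u^k$, for $0\le k<n$, have degree less than $n$ in $w$ and form a basis. The substitution $w\mapsto q^{-2}w$ sends $a$ to $-q^{-1}b$ and $b$ to $q^{-1}(a+\tau b)$. Therefore
\[
\Phi[f_k]=a^{2n}\cdot a^{n-1}\Bigl(u^k\,\bt(u)+(-1)^kq^2\,u^{n-1-k}(1+\tau u)^k\Bigr).
\]
Multiplication by $a^{2n}=1+O(u)$ has determinant $1$, so this factor may be dropped. The coefficient of $f_i$ in what remains is
\[
\bt_{i-k}+(-1)^kq^2\binom{k}{n-1-i}\tau^{\,i+k+1-n}.
\]
Dividing each row by $q$ gives~\eqref{eq:det}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:commute}]
By Theorem~\ref{th:det}, $\bA\bM$ lies in $\mathcal{R}$. It therefore commutes with every $\bt_m$, and with $H=\bt_0^{-1}\bt_1$. Using~\eqref{eq:adjoint},
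\[
\bt_m\bA\bM=\bA\bM\bt_m=\bA\,\bt_{2n-m}^{\tp}\bM,\qquad H\bA\bM=\bA\bM H=\bA H^{\tp}\bM .
\]
Cancel $\bM$ over $\mathbb{Q}(q)$. The resulting identities are polynomial in $\tau$, so they hold for every value of $\tau$, including those for which $\bM$ is singular.
\end{proof}

\end{document}
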